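\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\BB}{\mathbb B}
\newcommand{\PP}{\mathbb P}
\newcommand{\e}{\mathbf e}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cY}{\mathcal Y}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tv}{tv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title[Peano property for complex Weierstrass functions]
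{Peano property for all supercritical complex Weierstrass functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the curve $x\mapsto\sum_{n\ge0}\lambda^n\exp(2\pi i b^nx)$ covers an open
subset of the plane for every integer $b\ge2$ and every $\lambda\in(b^{-1/2},1)$. The bound
$b^{-1/2}$ cannot be lowered. The result follows from the existence of a H\"older continuous
local time, which also gives the size of the fibres and of the graph.
\end{abstract}

\maketitle

\section{Introduction}\label{S-1}

A \emph{Peano curve} is a continuous plane curve whose image has non-empty interior. Among the
simplest explicit candidates are the boundary values of lacunary power series. Given an integer
$b\ge2$ and $0<\lambda<1$, consider the \emph{complex Weierstrass function}
\[
W(x)=\sum_{n=0}^\infty\lambda^n\e(b^nx),\qquad\text{where }\e(x)=\exp(2\pi ix),
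\]
and put $H=\log(1/\lambda)/\log b$. When $H<1$, the function $W$ is H\"older continuous with
exponent $H$. Its image is then covered by $b^n$ discs of radius $O(\lambda^n)$, of total area
$O((b\lambda^2)^n)$. If nothing forces these discs to accumulate on a thin set, one expects $W$
to be a Peano curve as soon as
\begin{equation}\label{e-super}
b\lambda^2>1,\qquad\text{that is,}\qquad H<1/2.
\end{equation}
We call such parameters \emph{supercritical}. If $b\lambda^2<1$, then $W$ is H\"older with an
exponent larger than $1/2$ and its image has zero area.

Lacunary Peano curves were discovered by Salem and Zygmund \cite{SZ45}, and their theorem was
extended to all Hadamard gaps by Kahane, Weiss and Weiss \cite{KWW63}. Belov \cite{Bel90}
answered a question from \cite{SZ45} by showing that the boundary values of an analytic function
can form a Peano curve with H\"older exponent arbitrarily close to $1/2$. For a prescribed base
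$b$ the following is known; see also Bara\'nski \cite{Bar02}.

\begin{thm}[\cite{KWW63,Bar02}]\label{thm-old}
For every integer $b\ge2$ there is $\lambda_0(b)<1$ such that $W$ is a Peano curve whenever
$\lambda_0(b)<\lambda<1$.
\end{thm}

As far as we know, the threshold \eqref{e-super} has not been reached for any $b$. The
corresponding questions about dimension are better understood. Shen \cite{She18} and Ren and
Shen \cite{RS21} determined the Hausdorff dimension of the graphs of real Weierstrass functions
with integer base. Ren and Shen \cite{RS24} then treated vector-valued functions; under
\eqref{e-super} their formula gives $3-2H$ for the graph of $W$. Dimensions for randomized
versions of $W$ are obtained in \cite{LLZ26,LZ26}. Such results do not produce interior points,
or even positive area.

A finer object than the image is the \emph{occupation measure}
\[
\nu(E)=\cL^1\{x\in[0,1]:\ W(x)\in E\},\qquad E\subset\CC\text{ Borel},
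\]
where $\cL^d$ is Lebesgue measure on $\R^d$. The density of $\nu$, when it exists, is called the
\emph{local time} of $W$. Geman and Horowitz \cite{GH80} asked which functions given by Fourier
series have a local time. Buczolich, K\"aenm\"aki and Maga \cite{BKM25} proved that a prevalent
real function of Weierstrass type has one.

In this paper we settle the Peano problem, and the problem of the local time, in the whole
supercritical range. Our main result is stated below. It is complemented in Section~\ref{S-6} by
a description of the fibres and of the graph of $W$ (Theorem~\ref{thm-comp}).

\begin{thm}\label{thm-main}
Let $b\ge2$ be an integer, let $b^{-1/2}<\lambda<1$, and set $X=W([0,1])$.
\begin{itemize}
\item[(i)] The measure $\nu$ has a H\"older continuous density $\ell$ with respect to $\cL^2$.
\item[(ii)] There is $c>0$ such that, for every interval $J\subset[0,1]$, the set $W(J)$ contains
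a disc of radius $c|J|^H$. In particular $W$ is a Peano curve, and $X$ is the closure of its
interior.
\item[(iii)] The measure $\nu$ is equivalent to the restriction of $\cL^2$ to $X$, and
$\cL^2(\partial X)=0$.
\end{itemize}
\end{thm}

\begin{ex}
The series $\sum_{n\ge0}\lambda^nz^{2^n}$ maps the unit circle onto a set with interior points
for every $\lambda\in(1/\sqrt2,1)$. For $\lambda=3/4$, Theorem~\ref{thm-comp} shows that the
preimage of almost every point of this set has positive and finite Hausdorff measure in dimension
$\log_2(9/8)$.
\end{ex}

\begin{rem}
The radius in (ii) is of the best possible order, since $W$ is $H$-H\"older. The only parameter
for which the Peano property is left undecided is $\lambda=b^{-1/2}$.
\end{rem}

Our strategy has a parallel in the multifractal analysis of self-affine measures by Barral and Feng
\cite[Section~5]{BF13}. To reach the points where a measure behaves exceptionally, they put on
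the symbolic space an auxiliary measure which attains the relevant growth rate. They confront it
with a counting bound valid at all points, which leaves this measure no freedom. Local masses are
computed by pulling balls back along cylinder maps, and regularity obtained in fewer dimensions is
fed into the next dimension.

We study the largest fibres of $W$. Our auxiliary measure is spread over a
nearly maximal fibre, and a counting bound forces it to branch at almost every step. The
geometric input in \cite{BF13} is transversality with respect to translation parameters, which
are not available here. Instead we change an early block and a late block of digits of $x$. The
two changes interact, and their commutator is a small translation of the plane which nearly
preserves the distribution of the values of $W$.

The main difficulty is that all these translations could be parallel. We exclude this in two
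steps. Let $\beta\ge\log(b\lambda^2)>0$ be the growth rate of the largest fibres. Invariance in
just one direction already forces the last digits of a nearly maximal fibre to have entropy rate
at least $\beta+\log(1/\lambda)$. On the other hand, digits that produce only parallel
translations have entropy rate at most $\log(1/\lambda)$. Hence a second direction must occur.

Several other ideas have well-known sources. The commutator is the temporal distance function of
Dolgopyat \cite{Dol98}, and invariance is deduced from commutators in the high entropy method of
Einsiedler and Katok \cite{EK03}. The alternative between small slices and local uniformity is in
the spirit of Hochman \cite{Hoc14}, Shmerkin \cite{Shm19} and Wu \cite{Wu25}, although we use none
of their theorems. The series $\Theta_\rho$ below goes back to Ledrappier \cite{Led92} and Tsujii
\cite{Tsu01}. Our last step, which combines a factor of full dimension with a factor having
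Fourier decay, is modelled on \cite{Shm14,SS16}.

The remaining sections are arranged as follows. Section~\ref{S-2} sets up the symbolic notation
and the renormalization of $W$. In Section~\ref{S-3} we prove a general non-concentration
criterion. In Section~\ref{S-4} we use it to bound the slices of $\Theta_\rho$.
Theorem~\ref{thm-main} is proved in Section~\ref{S-5} and complemented in Section~\ref{S-6}.
Section~\ref{S-7} contains some remarks, and Appendix~\ref{S-A} contains a Fourier estimate needed
in Section~\ref{S-5}.

\section{Preliminaries}\label{S-2}

From now on \eqref{e-super} is assumed, and $\gamma:=1/(b\lambda)$. Thus
\begin{equation}\label{e-gamma}
1/b<\gamma<\lambda,\qquad b\gamma=1/\lambda,\qquad b\gamma^2<1 .
\end{equation}
We identify $\CC$ with $\R^2$ and write $\BB(y,r)$ for a closed ball. The letter $K$ stands for
constants which may change from line to line. Terms $o(n)$ are uniform in all variables other
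than the fixed parameters.

\subsection{Words}
Let $\Sigma_n=\{0,\ldots,b-1\}^n$, and let $\Sigma$ be the set of infinite words over the same
alphabet. Put $S_j(x)=(x+j)/b$. For $A=j_1\ldots j_k$, put $S_A=S_{j_1}\circ\cdots\circ S_{j_k}$,
and let $A^*=j_k\ldots j_1$ be the reversed word. The sets $S_A[0,1]$, $A\in\Sigma_k$, are the
$b$-adic intervals of length $b^{-k}$. We shall use the following observation.
\begin{equation}\label{e-three}
\parbox{0.82\textwidth}{If three points are taken from three different intervals $S_A[0,1]$,
$A\in\Sigma_L$, then two of them are at distance at least $b^{-L}$.}
\end{equation}
If a sequence $N(n)\ge1$ is sub-multiplicative, then its \emph{growth rate}
$\beta=\lim_n\frac1n\log N(n)$ exists, and $N(n)\ge e^{\beta n}$ for every $n$.

\subsection{The solenoidal series}
For $0<\rho<1$, $x\in[0,1]$ and $J=j_1j_2\ldots\in\Sigma$, set
\[
\Theta_\rho(J,x)=\sum_{l=1}^\infty\rho^l\e(x_l),\qquad x_0=x,\quad x_l=S_{j_l}(x_{l-1}).
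\]
For $A\in\Sigma_k$ we have
\begin{equation}\label{e-theta}
\Theta_\rho(AJ,x)=\sum_{l=1}^k\rho^l\e(x_l)+\rho^k\Theta_\rho(J,S_{A^*}x),
\qquad \partial_x\Theta_\rho=2\pi i\,\Theta_{\rho/b},
\end{equation}
where the finite sum depends only on $A$ and $x$.

Let $\cQ_1$ be the set of maps $z\mapsto\operatorname{Re}(\bar\omega z)$ with $|\omega|=1$, and let
$\cQ_2$ consist of the identity map of $\CC$.

\begin{de}
For $d=1,2$, let $N_d(\rho,n)$ be the maximum, over $Q\in\cQ_d$, $x\in[0,1]$ and $y\in\R^d$, of
\[
\#\{A\in\Sigma_n:\ |Q\Theta_\rho(AJ,x)-y|\le\rho^n\text{ for some }J\in\Sigma\}.
\]
By \eqref{e-theta} this sequence is sub-multiplicative in $n$. Its growth rate is denoted by
$s_d(\rho)$.
\end{de}

\subsection{Renormalization}
Fix $K_0\ge4\pi^2/(1-\gamma)$. Let $\cP$ be the set of $C^2$ functions $\psi:[0,1]\to\CC$ with
$|\psi'|\le K_0$ and $|\psi''|\le K_0$. It contains $0$ and is invariant under the addition of
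constants. For $\psi\in\cP$ define
\[
F_\psi=W+\psi,\qquad \psi_j=\lambda^{-1}(\e+\psi)\circ S_j,\qquad \psi_{Aj}=(\psi_A)_j .
\]
When $\psi=0$ we write $\varphi_A$ for $\psi_A$.

\begin{lem}\label{lem-ren}
Let $\psi,\tilde\psi\in\cP$ and $A\in\Sigma_k$. Then
\begin{itemize}
\item[(i)] $\psi_A\in\cP$ and $F_\psi\circ S_A=\lambda^kF_{\psi_A}$;
\item[(ii)] $\psi_A'(x)=2\pi i\,\Theta_\gamma(A^*0^\infty,x)+O(\gamma^k)$ and
$|\psi_A'-\tilde\psi_A'|\le2K_0\gamma^k$;
\item[(iii)] $\diam F_\psi(S_A[0,1])\le K_1\lambda^k$, where $K_1=K_0+2/(1-\lambda)$.
\end{itemize}
\end{lem}

\begin{proof}
We have $W\circ S_j=\e\circ S_j+\lambda W$ and $\psi_j'=\gamma(2\pi i\e+\psi')\circ S_j$.
Iterating these identities gives (i) and (ii). Part (iii) follows from (i).
\end{proof}

Define
\[
N(n)=\max_{\psi\in\cP}\#\{A\in\Sigma_n:\ |F_\psi(S_Ax)|\le\lambda^n\text{ for some }x\in[0,1]\}.
\]
By Lemma~\ref{lem-ren}(i) this sequence is sub-multiplicative. Let $\beta_W$ be its growth rate.
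The $b^n$ values $W(S_A0)$, $A\in\Sigma_n$, lie in a union of $O(\lambda^{-2n})$ discs of radius
$\lambda^n$. Hence
\begin{equation}\label{e-betalow}
\beta_W\ge\log(b\lambda^2)>0 .
\end{equation}

\section{A non-concentration criterion}\label{S-3}

Let $1\le v\le d\le2$ be integers. For a map $Y:\Sigma_n\to\R^d$ and $s>0$, set
\[
M_Y(s)=\max_{y\in\R^d}\#\{I\in\Sigma_n:\ |Y(I)-y|\le s\}.
\]
For $k\le m\le n$ and words $A,A'\in\Sigma_k$, $B\in\Sigma_{m-k}$, $C,C'\in\Sigma_{n-m}$, define
the \emph{commutator}
\[
[A,A';C,C']_B=Y(ABC)-Y(A'BC)-Y(ABC')+Y(A'BC').
\]

\begin{de}\label{de-adm}
Let $\beta>0$. For each large $n$ let $\cY_n$ be a family of maps $Y:\Sigma_n\to\R^d$. We call
$(\cY_n)$ \emph{$(\beta,v)$-admissible} if there are constants $K_2\ge1$,
$\kappa,c_0,\tau,\tau'\in(0,1)$ and $a,a',a_1>0$ with
\[
a+\tau'\log b<a_1,\qquad a'<\beta,
\]
such that, with $t=\lfloor\tau n\rfloor$, the following hold uniformly in $Y\in\cY_n$.
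\begin{itemize}
\item[(A1)] There is a sequence $\mathsf N(l)=e^{\beta l+o(l)}$, independent of $n$, with the
following property. For $y\in\R^d$, $A\in\Sigma_k$ and $l\le n-k$, at most $\mathsf N(l)$ words
$B\in\Sigma_l$ are such that $AB$ is a prefix of some $I$ with $|Y(I)-y|\le1$.
\item[(A2)] For $y\in\R^d$ and $D\in\Sigma_t$,
\[
\#\{A\in\Sigma_{n-t}:\ |Y(AD)-y|\le1\}\le e^{\beta n-a_1t+o(n)} .
\]
\item[(A3)] To each integer $k\in[n-t,n-\tau't]$ there corresponds an integer
$m(k)\in[k,n-\sqrt n\,]$, possibly depending on $Y$, with $m(k')-m(k)\ge c_0(k'-k)-1$ for $k<k'$.
For $m=m(k)$,
\[
|[A,A';C,C']_B|\le K_2\kappa^l
\]
whenever $A$ and $A'$ have a common suffix of length $l\ge0$.
\item[(A4)] For each large $L$ there is $\sigma\in(0,1]$ such that the following holds for all
large $n$, all $k$ as in (A3) and all $B\in\Sigma_{m(k)-k}$. Suppose that $\cA\subset\Sigma_k$
has more than $e^{aL}$ distinct suffixes of length $L$, that $\cC\subset\Sigma_{n-m(k)}$ has more
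than $e^{a'L}$ distinct prefixes of length $L$, and that $V\subset\R^d$ is a subspace of
dimension less than $v$. Then
\[
\dist([A,A';C,C']_B,V)\ge\sigma\qquad\text{for some }A,A'\in\cA\text{ and }C,C'\in\cC .
\]
\end{itemize}
\end{de}

The next proposition says that wherever the values of $Y$ have nearly the largest concentration
allowed by (A1), they are spread out in at least $v$ directions.

\begin{pro}\label{pro-crit}
Suppose that $(\cY_n)$ is $(\beta,v)$-admissible. Then there is $c>0$ with the following property.
For every $\eps\in(0,1)$ and every $R\ge R_0(\eps)$, there is $n_0$ such that
\[
M_Y(1)\le R^{\eps-v}M_Y(R)+e^{(\beta-c)n}\qquad\text{for all }n\ge n_0\text{ and }Y\in\cY_n .
\]
\end{pro}

\begin{proof}
We first fix the constants that do not depend on $\eps$ or $R$. Choose $\theta\in(0,1)$ with
$a+(\tau'+4\theta)\log b\le a_1$, and put
\[
\delta=4^{-1/\theta},\qquad \theta'=\frac{c_0\theta\tau(1-\tau')}{10},\qquad
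\eps'=\frac{(\beta-a')\theta'}4,\qquad c=\min\Big\{\eps',\frac{\theta\tau\log b}2\Big\}.
\]
Choose $K_*\ge1$ so that $\mathsf N(l)\le K_*e^{(\beta+\eps')l}$ for all $l\ge0$. Fix
$L\ge1/\theta$ so large that (A4) applies and $(2K_*)^{1/L}\le e^{\eps'}$. Let $\sigma$ be given by
(A4), and put $r=\sigma/5$.

Now fix $\eps$ and a large $R\ge2$. Suppose that for infinitely many $n$ there is $Y\in\cY_n$ with
\begin{equation}\label{e-contra}
M_Y(1)>R^{\eps-v}M_Y(R)\qquad\text{and}\qquad M_Y(1)>e^{(\beta-c)n}.
\end{equation}
All limits below are taken along these $n$. After adding a constant to $Y$, we may assume that
\[
\Omega=\{I\in\Sigma_n:\ |Y(I)|\le r\}
\]
has $M_Y(r)$ elements. Thus $M_Y(1)\le K\#\Omega$, with $K$ depending only on $r$.

\medskip\noindent\emph{The auxiliary measure.}
Let $w(y)=e^{-|y|/R}$, and let $g$ be the probability density on $\R^d$ proportional to
$e^{-|y|/r}$. Write $\|f\|=\int|f|w\,d\cL^d$ and $T_sf(y)=f(y-s)$. For positive functions $f,f'$ of
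finite norm, put
\[
\tv(f,f')=\Big\|\frac f{\|f\|}-\frac{f'}{\|f'\|}\Big\| .
\]
This satisfies the triangle inequality. Since $\log w$ is $(1/R)$-Lipschitz and $r/R\le1/10$,
\begin{equation}\label{e-norm}
\|T_sf\|\le e^{|s|/R}\|f\|,\qquad \tfrac12w(y)\le\|T_yg\|\le2w(y).
\end{equation}
We also have
\begin{equation}\label{e-tv}
\tv(f,f')\le\frac{2\|f-f'\|}{\|f\|},\qquad \tv(T_sf,T_sf')\le2e^{2|s|/R}\tv(f,f').
\end{equation}
The first inequality holds in any normed space, and the second follows from it and \eqref{e-norm}.

For a word $D$ of length $|D|\le n$, set
\[
f_D=\sum_{A\in\Sigma_{n-|D|}}T_{Y(AD)}\,g ,
\]
and let $Z=\|f_\emptyset\|$. Cover $\R^d$ by a lattice of balls of radius $R$. Then \eqref{e-norm}
and \eqref{e-contra} give
\begin{equation}\label{e-Z}
\frac{\#\Omega}6\le Z\le\sum_{I\in\Sigma_n}\Big(1+\frac{|Y(I)|}R\Big)\|T_{Y(I)}g\|
\le KM_Y(R)\le KR^{v-\eps}\#\Omega,
\end{equation}
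with $K$ independent of $R$ and $n$. In particular $Z\ge e^{(\beta-c)n}/K$.

Let $(I,z)\in\Sigma_n\times\R^d$ be a random pair with density $g(z-Y(I))w(z)/Z$, and let $\PP$ be
its law. The probability that $I$ ends with $D$ is $\|f_D\|/Z$. Given this event, $z$ has density
$f_Dw/\|f_D\|$, and a word $E$ immediately precedes $D$ with probability
\[
p(E|D)=\|f_{ED}\|/\|f_D\| .
\]

Put $h=\lfloor(1-\tau')t/L\rfloor$ and $k_j=n-t+jL$ for $1\le j\le h$. Let $D_j(I)$ be the suffix of
$I$ of length $n-k_j$. Let $l\ge L$ and $\eta>0$ be the constants of Lemma~\ref{lem-key} below;
they do not depend on $n$. We say that a word $D$ of length $n-k_j$ is
\begin{itemize}
\item \emph{coherent} if $\sum_{E\in\Sigma_l}p(E|D)\tv(f_{ED},f_D)^2\le\eta$;
\item \emph{spread} if $\sum_{E\in\mathcal S}p(E|D)<1-\delta$ for every $\mathcal S\subset\Sigma_L$
with $\#\mathcal S\le e^{aL}$;
\item \emph{flat} if $\#\{A:\ AD\in\Omega\}\le R^{\eps/2-v}\|f_D\|$.
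\end{itemize}

\begin{lem}\label{lem-key}
If $R$ is large enough, then $l$ and $\eta$ can be chosen so that the following holds for all
large $n$. Let $1\le j\le h$, $A_0\in\Sigma_{k_j}$ and $B\in\Sigma_{m(k_j)-k_j}$. Let $\cC$ be the
set of words $C$ such that $A_0BC\in\Omega$ and $BC$ is coherent, spread and not flat. Then $\cC$
has at most $e^{a'L}$ distinct prefixes of length $L$.
\end{lem}

We postpone the proof of the lemma, and obtain a contradiction from it in four steps.

\medskip\noindent\emph{Step 1: many words have no flat suffix.}
Group the words for which some $D_j(I)$ is flat according to the shortest such suffix. These
groups are disjoint. So by \eqref{e-Z} they contain at most
$R^{\eps/2-v}Z\le KR^{-\eps/2}\#\Omega$ elements of $\Omega$, which is at most $\#\Omega/2$ when $R$
is large. Let $\Omega_0$ be the set of $I\in\Omega$ for which no $D_j(I)$ is flat. Each element of
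$\Omega$ has probability at least $1/(6Z)$. Therefore
\begin{equation}\label{e-Omega0}
\PP(I\in\Omega_0)\ge\frac{\#\Omega}{12Z}\ge\frac1{KR^v}.
\end{equation}

\medskip\noindent\emph{Step 2: most suffixes are coherent.}
The mutual information between $z$ and $I$ is at most the expected relative entropy of the law of
$z$ given $I$ with respect to any fixed probability density (see \cite{CT06} for this and the other
facts about information used here). Taking the density $w/\int w$, we obtain the bound
\[
\mathbb E\log\frac{\sup g\cdot\int w}{\|T_{Y(I)}g\|}
\le\log\Big(2\sup g\cdot\int w\Big)+\frac{\mathbb E|Y(I)|}R .
\]
By \eqref{e-Z}, this is bounded independently of $n$.

Reveal the letters of $I$ from right to left. By Pinsker's inequality, the expectation of
$\sum_{E\in\Sigma_l}p(E|D_j)\tv(f_{ED_j},f_{D_j})^2$ is at most twice the conditional mutual
information, given $D_j$, between $z$ and the $l$ letters preceding $D_j$. By the chain rule, the
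sum of these informations over $j$ is at most $l$ times the mutual information between $z$ and $I$.
So the expected number of $j$ for which $D_j(I)$ is not coherent is bounded. With probability
$1-o(1)$, this number is at most $\theta h/2$.

\medskip\noindent\emph{Step 3: many suffixes are spread.}
For each word $D$ that is not spread, choose $\mathcal S(D)\subset\Sigma_L$ with at most $e^{aL}$
elements and with conditional probability at least $1-\delta$. Call $j$ an \emph{exit} of $I$ if
$D_j(I)$ is not spread and the $L$ letters preceding it do not form a word of $\mathcal S(D_j(I))$.
By successive conditioning, the probability of having at least $\theta h$ exits is at most
$2^h\delta^{\theta h}=2^{-h}$.

Consider the words with fewer than $\theta h$ exits and fewer than $\theta h$ spread suffixes $D_j$.
Choose the set of these indices, and then read the word from right to left. This shows that the
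suffix of length $t$ of such a word takes at most
\[
2^h\,b^{\tau't+L}\,b^{2\theta hL}\,e^{ahL}\le b^L\exp\big(t(a+(\tau'+3\theta)\log b)\big)
\]
values. By (A2) and the lower bound on $Z$, each value has probability at most
$e^{-a_1t+cn+o(n)}$. The total probability is at most $\exp(-\theta t\log b+cn+o(n))$, which tends
to $0$. Hence, with probability $1-o(1)$, at least $\theta h$ of the suffixes $D_j(I)$ are spread.

\medskip\noindent\emph{Step 4: counting.}
Let $\Omega_1$ be the set of $I\in\Omega_0$ for which at least $\theta h/2$ of the $D_j(I)$ are both
coherent and spread. By \eqref{e-Omega0} and Steps 2 and 3, $\PP(I\in\Omega_1)$ is bounded away
from $0$. Each word has probability at most $2/Z$. Hence
\begin{equation}\label{e-lower}
\#\Omega_1\ge e^{(\beta-c)n-O(1)} .
\end{equation}

Let $I\in\Omega_1$, and keep every $\lceil2/c_0\rceil$-th of its coherent and spread indices. For
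large $n$ we can select in this way $h'=\lfloor\theta'n/L\rfloor$ indices $j$. By (A3), the blocks
$(m(k_j),m(k_j)+L]$ of the selected indices are disjoint and contained in $[1,n]$. There are at most
$2^h$ possible selections.

Fix a selection, and read $I$ from left to right. Given the preceding letters, a selected block
takes at most $e^{a'L}$ values, by Lemma~\ref{lem-key}. Each of the $h'+1$ remaining segments, of
length $l'$ say, takes at most $K_*e^{(\beta+\eps')l'}$ values, by (A1). Since $h,h'\le n/L$,
\[
\#\Omega_1\le2^hK_*^{h'+1}e^{a'Lh'}e^{(\beta+\eps')(n-Lh')}
\le Ke^{(\beta+2\eps'-(\beta-a')\theta')n}=Ke^{(\beta-2\eps')n}.
\]
This contradicts \eqref{e-lower}, because $c\le\eps'$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem-key}]
Write $k=k_j$. Suppose that $\cC$ has more than $e^{a'L}$ prefixes of length $L$. Fix $C_*\in\cC$
and put $D=BC_*$. We shall show that $D$ is flat, contrary to the definition of $\cC$. In this proof
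$K$ is independent of $R$, $l$, $\eta$ and $n$.

Call $E\in\Sigma_l$ \emph{heavy} if $p(E|D)\ge\delta b^{-l}$. The heavy words have total conditional
probability greater than $1-\delta$. Since $D$ is spread, the set
\[
\cA=\{0^{k-l}E:\ E\text{ is heavy}\}
\]
has more than $e^{aL}$ distinct suffixes of length $L$.

For $A\in\Sigma_k$ and $C\in\cC$, put $s(A,C)=Y(ABC)-Y(ABC_*)$. Then
\[
s(A,C)-s(A',C)=[A,A';C,C_*]_B .
\]
We have $|s(A_0,C)|\le2r$, so (A3) gives $|s(A,C)|\le K_2+1$ for all $A$. Thus $f_{EBC}$ is obtained
from $f_{ED}$ by translating each term by at most $K_2+1$. By \eqref{e-norm},
\[
p(E|BC)\ge e^{-2(K_2+1)}p(E|D)\qquad(E\in\Sigma_l).
\]
Both $D$ and $BC$ are coherent. So for heavy $E$,
\begin{equation}\label{e-coh}
\tv(f_{ED},f_D)+\tv(f_{EBC},f_{BC})\le K(b^l\eta)^{1/2}.
\end{equation}

Let $A=0^{k-l}E\in\cA$. By (A3), $|s(A',C)-s(A,C)|\le K_2\kappa^l$ for every $A'$ ending with $E$.
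Since $\log g$ is $(1/r)$-Lipschitz, the ratio $f_{EBC}/T_{s(A,C)}f_{ED}$ lies everywhere between
$\exp(-K_2\kappa^l/r)$ and $\exp(K_2\kappa^l/r)$. Together with \eqref{e-tv} and \eqref{e-coh}, this
gives
\[
\tv(T_{s(A,C)}f_D,f_{BC})\le K\big(\kappa^l+(b^l\eta)^{1/2}\big)\qquad(A\in\cA,\ C\in\cC).
\]
Compare two words $A,A'\in\cA$ and use \eqref{e-tv} again. Choosing first $l$ large and then $\eta$
small, we obtain
\begin{equation}\label{e-inv}
\tv(T_sf_D,f_D)\le R^{-3}\qquad\text{for all }s=[A,A';C,C_*]_B,\quad A,A'\in\cA,\ C\in\cC .
\end{equation}

Note that $[A,A';C,C']_B=[A,A';C,C_*]_B-[A,A';C',C_*]_B$. Applying (A4) $v$ times, we find vectors
$s_1,\ldots,s_v$ as in \eqref{e-inv} such that $|s_i|\le K_2$ and each $s_i$ is at distance at least
$\sigma/2$ from the span of the preceding ones. Consider the points $s=\sum_in_is_i$ with integers
$0\le n_i\le R$. There are more than $R^v$ of them, and they satisfy $|s|\le2K_2R$. They are
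$\sigma/2$-separated, so the balls $\BB(s,r)$ are disjoint. Hence one of these points satisfies
\[
\int_{\BB(s,r)}f_Dw\le R^{-v}\|f_D\| .
\]
By \eqref{e-inv}, \eqref{e-tv} and the triangle inequality, $\tv(T_sf_D,f_D)\le KR^{-2}$. Moreover
$\|T_sf_D\|\le K\|f_D\|$, and $w\ge1/K$ on $\BB(s,r)$. Therefore
\[
\int_{\BB(0,r)}f_D\le K\int_{\BB(s,r)}(T_sf_D)w\le K(R^{-v}+R^{-2})\|f_D\| .
\]
Each word $AD\in\Omega$ contributes at least $e^{-2}/2$ to the left-hand side. Since $v\le2$, we get
$\#\{A:AD\in\Omega\}\le KR^{-v}\|f_D\|$. So $D$ is flat as soon as $R^{\eps/2}\ge K$.
\end{proof}

\section{Slices of the solenoidal series}\label{S-4}

To verify (A4) for $W$ we need to know how many words can have nearly the same slope, or slopes
close to a given line. This is the content of the next proposition.

\begin{pro}\label{pro-sol}
For $0<\rho<1$ and $d=1,2$, we have $s_d(\rho)\le\max\{0,\log(b\rho^d)\}$. In particular
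\begin{equation}\label{e-sol}
s_1(\gamma)\le\log(1/\lambda),\qquad s_2(\gamma)=0 .
\end{equation}
\end{pro}

Differentiation replaces $\rho$ by $\rho/b$. We use this to reduce the proposition to the case of
very small $\rho$, which is elementary.

\begin{lem}\label{lem-small}
$s_1(\rho)\to0$ as $\rho\to0$.
\end{lem}

\begin{proof}
Let $L\ge1$ and $\rho<b^{-L-2}$. Fix $x$, $y$, $n$ and $Q\in\cQ_1$, so that
$Q\e(\xi)=\cos2\pi(\xi-\alpha)$ for some $\alpha$. Consider the tree of prefixes of the words counted
in the definition of $N_1(\rho,n)$.

Suppose that a vertex $A$ of length $k\le n-2$ has two children $Aj$ and $Aj'$, and put
$\xi=S_{A^*}x$. By \eqref{e-theta},
\[
|Q\e(S_j\xi)-Q\e(S_{j'}\xi)|\le2\rho^{n-k-1}+\frac{2\rho}{1-\rho}\le6\rho .
\]
The left-hand side equals
\[
2\Big|\sin\frac{\pi(j-j')}b\Big|\,\Big|\sin\pi\Big(\frac{2\xi+j+j'}b-2\alpha\Big)\Big|
\ge\frac8b\dist\Big(\frac{2\xi+j+j'}b-2\alpha,\Z\Big).
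\]
Hence $\dist(2\xi-2b\alpha,\Z)\le b^2\rho$. So $\xi$ lies in a fixed union of at most three intervals
of length $b^2\rho<b^{-L}$.

For $i<L$, the points $\xi$ attached to the descendants of a given vertex $i$ generations below it
are $b^{-i}$-separated. Thus at most three of these descendants branch, as long as their length is
at most $n-2$. It follows that a vertex of length at most $n-L-1$ has at most $1+3bL$ descendants
$L$ generations below it. Therefore $s_1(\rho)\le L^{-1}\log(1+3bL)$.
\end{proof}

\begin{lem}\label{lem-step}
For $0<\rho<1$ and $d=1,2$, we have $s_d(\rho)\le\max\{s_1(\rho/b),\log(b\rho^d)\}$.
\end{lem}

\begin{proof}
Suppose that $\beta:=s_d(\rho)$ exceeds the right-hand side. Then $\beta>0$. Let $\cY_n$ consist of
the maps
\[
Y(I)=\rho^{-n}Q\Theta_\rho(I0^\infty,x),\qquad Q\in\cQ_d,\ x\in[0,1].
\]
We claim that $(\cY_n)$ is $(\beta,d)$-admissible, with
\[
\tau=\tfrac12,\qquad a_1=\beta,\qquad a=\frac\beta2,\qquad\tau'=\frac\beta{4\log b},\qquad
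s_1(\rho/b)<a'<\beta .
\]
By \eqref{e-theta}, (A1) holds with $\mathsf N(l)=N_d(\rho,l)$. The count in (A2) is at most
$N_d(\rho,n-t)$, so (A2) holds too.

Put $c_0=\log b/\log(b/\rho)$ and $m=m(k)=\lceil c_0k+(1-c_0)n\rceil$. For $k$ in the range of (A3),
both $m-k$ and $n-m$ are at least a positive multiple of $n$, and
\[
q:=\rho^{m-n}b^{k-m}\in(\rho/b,1].
\]
Write $\xi=S_{A^*}x$, $\xi'=S_{A'^*}x$, $z=S_{B^*}0$ and
$G=\Theta_\rho(C0^\infty,\cdot)-\Theta_\rho(C'0^\infty,\cdot)$. By \eqref{e-theta} and Taylor's formula,
\begin{equation}\label{e-com1}
\begin{split}
[A,A';C,C']_B&=\rho^{m-n}Q\big(G(S_{B^*}\xi)-G(S_{B^*}\xi')\big)\\
&=q(\xi-\xi')\big(QG'(z)+O(b^{k-m})\big).
\end{split}
\end{equation}
If $A$ and $A'$ have a common suffix of length $l$, then $|\xi-\xi'|\le b^{-l}$. This gives (A3)
with $\kappa=1/b$.

Let $L$ be so large that $e^{aL}\ge2$ and $e^{a'L}\ge N_1(\rho/b,L)$, and let $\cA,\cC,V$ be as in
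(A4). By \eqref{e-three}, there are $A,A'\in\cA$ with $|\xi-\xi'|\ge b^{-L}$. Let $\omega$ be a unit
vector of $\R^d$ orthogonal to $V$. The map $Q'(\zeta)=\langle\omega,Q(i\zeta)\rangle$ belongs to
$\cQ_1$. By the definition of $N_1(\rho/b,L)$, there are $C,C'\in\cC$ with
\[
|Q'\Theta_{\rho/b}(C0^\infty,z)-Q'\Theta_{\rho/b}(C'0^\infty,z)|>(\rho/b)^L .
\]
By \eqref{e-theta}, this means that $|\langle\omega,QG'(z)\rangle|>2\pi(\rho/b)^L$. Now
\eqref{e-com1} gives (A4) with $\sigma=b^{-L}(\rho/b)^{L+1}$. The claim is proved.

We have $N_d(\rho,n)\le K\max_{Y\in\cY_n}M_Y(1)$, with $K$ depending only on $\rho$. Also
$M_Y(\rho^{-l})\le b^lN_d(\rho,n-l)$. Choose $\eps$ with $b\rho^{d-\eps}<e^\beta$, and then $l$ so
large that $\rho^{-l}\ge R_0(\eps)$ and $K(b\rho^{d-\eps})^l\le e^{\beta l}/2$.
Proposition~\ref{pro-crit} with $R=\rho^{-l}$ gives, for all large $n$,
\[
e^{-\beta n}N_d(\rho,n)\le\tfrac12e^{-\beta(n-l)}N_d(\rho,n-l)+Ke^{-cn}.
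\]
Hence $e^{-\beta n}N_d(\rho,n)\to0$. This is impossible for a sub-multiplicative sequence with
growth rate $\beta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro-sol}]
For $j\ge1$ we have $\log(b\cdot\rho b^{-j})<0$. So Lemma~\ref{lem-step} gives
$s_1(\rho b^{-j})\le s_1(\rho b^{-j-1})$. By Lemma~\ref{lem-small}, it follows that $s_1(\rho/b)=0$.
One more application of Lemma~\ref{lem-step} proves the first assertion, and \eqref{e-sol} follows
from \eqref{e-gamma}.
\end{proof}

\section{The proof of Theorem~\ref{thm-main}}\label{S-5}

In this section $\beta=\beta_W$. For integers $n\ge1$ and $u\ge0$, define
\[
N(n,u)=\max_{\psi\in\cP,\ x\in[0,1]}\#\{I\in\Sigma_n:\ |F_\psi(S_Ix)|\le\lambda^{n+u}\}.
\]
This quantity is non-increasing in $u$, and $N(n,0)\le N(n)$. Since constants may be added to
$\psi$, it also bounds the corresponding count for discs with any centre.

\begin{pro}\label{pro-fine}
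For $v=1,2$ there is $c_v\in(0,1]$ such that
\begin{equation}\label{e-fine}
N(n,u)\le\lambda^{vu}e^{\beta n+o(n)}\qquad\text{uniformly for }0\le u\le c_vn .
\end{equation}
Moreover $\beta=\log(b\lambda^2)$.
\end{pro}

\begin{proof}
We prove \eqref{e-fine} first for $v=1$ and then for $v=2$, by the same argument. Set
\[
(\tau,a_1)=\begin{cases}(1/2,\ \beta)&\text{if }v=1,\\
(c_1/2,\ \beta+\log(1/\lambda))&\text{if }v=2.\end{cases}
\]
In both cases put $a=a_1-\beta/2$, $a'=\beta/2$ and $\tau'=\beta/(4\log b)$. By \eqref{e-betalow} and
\eqref{e-sol},
\begin{equation}\label{e-margin}
a>s_2(\gamma)\quad\text{if }v=1,\qquad\qquad a>s_1(\gamma)\quad\text{if }v=2 .
\end{equation}
Let $\cY_n$ consist of the maps
\[
Y(I)=\lambda^{-n-u}F_\psi(S_Ix),\qquad\psi\in\cP,\quad x\in[0,1],\quad0\le u\le\tau\tau'n/2 .
\]
We check that $(\cY_n)$ is $(\beta,v)$-admissible, with $d=2$.

By Lemma~\ref{lem-ren}(i), (A1) holds with $\mathsf N(l)=N(l)$. The count in (A2) is at most
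$N(n-t,t+u)\le N(n-t,t)$. For $v=1$, this is at most $N(n-t)=e^{\beta n-\beta t+o(n)}$. For $v=2$ we
have $t\le c_1(n-t)$, so the case $v=1$ of \eqref{e-fine} bounds it by
$\lambda^te^{\beta n-\beta t+o(n)}$. In both cases (A2) holds.

Put $c_0=1-H$ and $m=m(k)=k+\lceil H(n+u-k)\rceil$. For $k$ in the range of (A3) we have
$m-k\ge H\tau't$. As $H<1/2$, we also have $n-m\ge(\tau't-u)/2-1\ge\tau\tau'n/4-2$. Furthermore
\[
q:=\lambda^{k-n-u}b^{k-m}\in(1/b,1].
\]
Write $G=\psi_A-\psi_{A'}$ and $z=S_B0$. By Lemma~\ref{lem-ren}(i),
$Y(ABC)=\lambda^{k-n-u}(W+\psi_A)(S_{BC}x)$. The terms involving $W$ cancel in the commutator, and so
\begin{equation}\label{e-com2}
\begin{split}
[A,A';C,C']_B&=\lambda^{k-n-u}\big(G(S_{BC}x)-G(S_{BC'}x)\big)\\
&=q(S_Cx-S_{C'}x)\big(G'(z)+O(b^{k-m})\big).
\end{split}
\end{equation}
If $A$ and $A'$ have a common suffix of length $l$, then $|G'|\le2K_0\gamma^l$ by
Lemma~\ref{lem-ren}(ii). So the first line of \eqref{e-com2} gives (A3) with $\kappa=\gamma$.

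Let $L$ be large, and let $\cA,\cC,V$ be as in (A4). By \eqref{e-three}, there are $C,C'\in\cC$ with
$|S_Cx-S_{C'}x|\ge b^{-L}$. If $v=1$, then $V=\{0\}$; let $Q\in\cQ_2$ be the identity. If $v=2$, let
$Q\in\cQ_1$ be such that $|Q\zeta|\le\dist(i\zeta,V)$ for all $\zeta\in\CC$. By \eqref{e-margin}, the
words $A^*$ with $A\in\cA$ have more than $N_{3-v}(\gamma,L)$ distinct prefixes of length $L$. So
there are $A,A'\in\cA$ with
\[
|Q\Theta_\gamma(A^*0^\infty,z)-Q\Theta_\gamma(A'^*0^\infty,z)|>\gamma^L .
\]
By Lemma~\ref{lem-ren}(ii), $\dist(G'(z),V)\ge2\pi\gamma^L-O(\gamma^k)$. Since $k\ge n/2$,
\eqref{e-com2} gives (A4) with $\sigma=b^{-L-1}\gamma^L$.

Let $c$ be given by Proposition~\ref{pro-crit}. Fix $\eps\in(0,1)$, and take $R=\lambda^{-l}$ with $l$
so large that $R\ge R_0(\eps)$ and $R^{\eps-v}\le1/2$. For large $n$ and $l\le u\le\tau\tau'n/2$ we
obtain
\[
N(n,u)\le\lambda^{l(v-\eps)}N(n,u-l)+e^{(\beta-c)n}.
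\]
Iterating this inequality gives
\[
N(n,u)\le\lambda^{(u-l)(v-\eps)}N(n)+2e^{(\beta-c)n}\qquad(0\le u\le\tau\tau'n/2).
\]
Put $c_v=\min\{\tau\tau'/2,\ c/(2\log(1/\lambda))\}$, which does not depend on $\eps$. Then
$e^{-cn}\le\lambda^{vu}$ for $u\le c_vn$. Since $\eps$ is arbitrary, \eqref{e-fine} follows.

Finally, fix the last $u$ letters of a word of length $n+u$ and use Lemma~\ref{lem-ren}(iii). This
shows that $N(n+u)\le Kb^uN(n,u)$. With $u=\lfloor c_2n\rfloor$, the case $v=2$ of \eqref{e-fine}
yields
\[
(1+c_2)\beta\le\beta+c_2\log(b\lambda^2).
\]
Together with \eqref{e-betalow}, this proves that $\beta=\log(b\lambda^2)$.
\end{proof}

For $\psi\in\cP$, let $\nu_\psi$ be the image of $\cL^1|_{[0,1]}$ under $F_\psi$. We write
$\widehat\mu(\zeta)=\int\e(-\langle\zeta,y\rangle)\,d\mu(y)$ for the Fourier transform. The following
estimate is proved in Appendix~\ref{S-A}.

\begin{lem}\label{lem-Fourier}
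There is $\delta_0\in(0,1)$ such that $|\widehat\nu_\psi(\zeta)|\le K|\zeta|^{-\delta_0}$ for all
$\psi\in\cP$ and $\zeta\ne0$.
\end{lem}

\begin{pro}\label{pro-density}
There are $\alpha>0$ and $K_3$ such that every $\nu_\psi$, $\psi\in\cP$, has a density $\ell_\psi$
satisfying
\[
\ell_\psi(y)\le K_3,\qquad|\ell_\psi(y)-\ell_\psi(y')|\le K_3|y-y'|^\alpha\qquad(y,y'\in\CC).
\]
\end{pro}

\begin{proof}
For a function $f$ on $\R^2$ write $f_n(y)=\lambda^{-2n}f(\lambda^{-n}y)$. Let $\chi$ be a Schwartz
function such that $\widehat\chi$ has compact support and equals $1$ on the unit disc. Put
$\Delta=\chi_1-\chi$. Then $\widehat\Delta$ has compact support and vanishes on the unit disc. Let
$\widetilde\Delta$ be a Schwartz function with $\Delta*\widetilde\Delta=\Delta$, and let
$\Phi(y)=(1+|y|)^{-3}$. In this proof $\|\cdot\|_p$ is the $L^p(\cL^2)$ norm. We show that
\[
U_p(n):=\sup_{\psi\in\cP}\|\nu_\psi*\Delta_n\|_p
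\]
decays exponentially, first for $p=1$ and then for $p=\infty$.

Put $t=\lfloor c_2n/6\rfloor$ and $k=n-3t$, so that $3t\le c_2k$. Let $A\in\Sigma_k$,
$B\in\Sigma_{2t}$ and $z\in[0,1]$. By Lemma~\ref{lem-ren},
$|\psi_{AB}'-\varphi_B'|\le2K_0\gamma^{2t}\le2K_0\lambda^{2t}$, and hence
\begin{equation}\label{e-split}
F_\psi(S_{AB}z)=F_\psi(S_{AB}0)+\lambda^{n-t}\big(F_{\varphi_B}(z)-F_{\varphi_B}(0)\big)+O(\lambda^{n+t}).
\end{equation}
Let $\vartheta_B$ be the law of $F_\psi(S_{AB}0)$ when $A$ is uniform in $\Sigma_k$. Let $\mu_B$ be
the law of the second term in \eqref{e-split} when $z$ is uniform in $[0,1]$. Thus $\mu_B$ is the
image of a measure $\nu_{\tilde\psi}$, $\tilde\psi\in\cP$, under multiplication by $\lambda^{n-t}$.
Put
\[
\widetilde\nu=b^{-2t}\sum_{B\in\Sigma_{2t}}\vartheta_B*\mu_B .
\]
Proposition~\ref{pro-fine} gives
$\vartheta_B(\BB(y,\lambda^n))\le b^{-k}N(k,3t)\le\lambda^{2n}e^{o(n)}$ for every $y$. Therefore
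\begin{equation}\label{e-frost}
\|\vartheta_B*\Phi_n\|_\infty\le e^{o(n)},\qquad\|\vartheta_B*\Phi_n\|_1\le K .
\end{equation}
The same bounds hold with $\Delta$ or $\widetilde\Delta$ in place of $\Phi$. By \eqref{e-split} and
the mean value theorem,
$|\nu_\psi*\Delta_n-\widetilde\nu*\Delta_n|\le K\lambda^t\,\widetilde\nu*\Phi_n$. So
\begin{equation}\label{e-err}
\|\nu_\psi*\Delta_n-\widetilde\nu*\Delta_n\|_p\le\lambda^te^{o(n)}\qquad(p=1,\infty).
\end{equation}

By Lemma~\ref{lem-Fourier}, $|\widehat\mu_B|\le K\lambda^{\delta_0t}$ on the support of
$\widehat{\Delta_n}$. Plancherel's theorem and \eqref{e-frost} give
\[
\|\vartheta_B*\mu_B*\Delta_n\|_2\le K\lambda^{\delta_0t}\|\vartheta_B*\Delta_n\|_2
\le\lambda^{\delta_0t}e^{o(n)} .
\]
The measure $\vartheta_B*\mu_B$ is carried by a disc of bounded radius. Outside the
$1$-neighbourhood of this disc, the integral of $|\vartheta_B*\mu_B*\Delta_n|$ is $O(\lambda^n)$. By
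the Cauchy--Schwarz inequality and \eqref{e-err}, we conclude that
\begin{equation}\label{e-U1}
U_1(n)\le\lambda^{\delta_0t}e^{o(n)} .
\end{equation}

Next, $\vartheta_B*\mu_B*\Delta_n=(\vartheta_B*\widetilde\Delta_n)*(\mu_B*\Delta_n)$, and
$\|\mu_B*\Delta_n\|_1\le U_1(t)$ by scaling. Hence \eqref{e-frost} and \eqref{e-err} give
\[
U_\infty(n)\le e^{o(n)}\big(U_1(t)+\lambda^t\big).
\]
Since $t=\lfloor c_2n/6\rfloor$, the bound \eqref{e-U1} shows that $U_1$ decays exponentially. So
$U_\infty(n)\le Ke^{-c'n}$ for some $c'>0$.

Consequently $\nu_\psi*\chi+\sum_{n\ge0}\nu_\psi*\Delta_n$ converges uniformly, and its sum
$\ell_\psi$ is a bounded density of $\nu_\psi$. Convolving with $\nabla\widetilde\Delta_n$ shows that
$\|\nabla(\nu_\psi*\Delta_n)\|_\infty\le K\lambda^{-n}e^{-c'n}$. Therefore $\ell_\psi$ is H\"older
continuous with any exponent $\alpha<\min\{1,c'/\log(1/\lambda)\}$, uniformly in $\psi$.
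\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Part (i) is Proposition~\ref{pro-density} for $\psi=0$.

For $A\in\Sigma_k$, Lemma~\ref{lem-ren}(i) shows that the image of $\cL^1|_{S_A[0,1]}$ under $W$ has
the continuous density
\begin{equation}\label{e-pull}
\ell^A(y)=(b\lambda^2)^{-k}\ell_{\varphi_A}(\lambda^{-k}y).
\end{equation}
It vanishes outside the compact set $W(S_A[0,1])$, and $\ell=\sum_{A\in\Sigma_k}\ell^A$.

Each $\ell_\psi$ is a probability density carried by a set of diameter at most $K_1$. So its maximum
is at least $1/(\pi K_1^2)$. By Proposition~\ref{pro-density}, $\ell_\psi$ is positive on some disc
of radius $r_0>0$, where $r_0$ does not depend on $\psi$. By \eqref{e-pull},
\begin{equation}\label{e-disc}
W(S_A[0,1])\text{ contains a disc of radius }r_0\lambda^k\text{ on which }\ell>0 .
\end{equation}
Every interval $J\subset[0,1]$ contains some $S_A[0,1]$ with $b^{-k}\ge|J|/(2b)$. Since
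$\lambda^k=b^{-kH}$, part (ii) follows.

For (iii) we use a density argument, as in \cite{MS98} and \cite[Proposition~4.1]{BF13}. The set
$U=\{\ell>0\}$ is open and contained in $X$. By \eqref{e-disc} and Lemma~\ref{lem-ren}(iii), for every
$y\in X$ and every $k$, the disc $\BB(y,K_1\lambda^k)$ contains a disc of radius $r_0\lambda^k$ lying
in $U$. So $X\setminus U$ has no Lebesgue density point, and $\cL^2(X\setminus U)=0$. As
$\partial X\subset X\setminus U$, both assertions follow.
\end{proof}

\section{Fibres, graph and complements to Theorem~\ref{thm-main}}\label{S-6}

Let $\cH^s$ denote $s$-dimensional Hausdorff measure, and put $E_y=\{x\in[0,1]:W(x)=y\}$.

\begin{thm}\label{thm-comp}
Under the assumptions of Theorem~\ref{thm-main}, the following hold.
\begin{itemize}
\item[(i)] There is $K$ such that $K^{-1}\ell(y)\le\cH^{1-2H}(E_y)\le K\ell(y)$ for every $y\in\CC$.
Thus every fibre has Hausdorff dimension at most $1-2H$, with equality for $\cL^2$-a.e.\ $y\in X$.
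\item[(ii)] The graph $\{(x,W(x)):x\in[0,1]\}\subset\R^3$ has positive and finite
$\cH^{3-2H}$ measure.
\item[(iii)] The image of $\cL^1|_{[0,x]}$ under $W$ has a density $\ell(y,x)$ which is jointly
H\"older continuous in $(y,x)\in\CC\times[0,1]$.
\end{itemize}
\end{thm}

\begin{proof}
(i) Note that $(b\lambda^2)^{-k}=b^{-k(1-2H)}$. By Lemma~\ref{lem-ren}(iii), the number of intervals
$S_A[0,1]$, $A\in\Sigma_k$, that meet $E_y$ is at most
\[
b^k\nu(\BB(y,K_1\lambda^k))=\pi K_1^2(b\lambda^2)^k(\ell(y)+o(1)).
\]
This gives the upper bound. Since $\ell^A(y)=\sum_j\ell^{Aj}(y)$, the numbers $\ell^A(y)$ are the
masses of the cylinders for a measure on $\Sigma$. Its image in $[0,1]$ under $b$-adic expansion has
total mass $\ell(y)$ and is carried by $E_y$. By \eqref{e-pull}, it gives mass at most
$3K_3b^{-k(1-2H)}$ to any interval of length $b^{-k}$. The mass distribution principle gives the lower
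bound. The last assertion follows from Theorem~\ref{thm-main}(iii).

(ii) By Lemma~\ref{lem-ren}(iii), the graph is covered by $Kb^k(b\lambda)^{2k}=Kb^{k(3-2H)}$ cubes of
side $b^{-k}$. So its measure is finite. Now lift $\cL^1|_{[0,1]}$ to the graph. By \eqref{e-pull}, a
set of diameter at most $b^{-k}$ has mass at most
\[
3K_3(b\lambda^2)^{-k}\cdot\pi b^{-2k}=3\pi K_3b^{-k(3-2H)} .
\]
So the measure of the graph is positive, again by the mass distribution principle.

(iii) Decrease $\alpha$ so that $b\lambda^{2+\alpha}>1$. By \eqref{e-pull}, for $A\in\Sigma_k$ the
function $\ell^A$ is bounded by $K_3(b\lambda^2)^{-k}$, and its $\alpha$-H\"older constant is at most
$K(b\lambda^{2+\alpha})^{-k}$. Up to a countable set, an interval of length at most $b^{-k}$ is a
union of non-overlapping intervals $S_A[0,1]$ with $|A|\ge k$, using at most $2b$ words of each
length. Summing the corresponding functions $\ell^A$ shows that $\ell(y,x)$ exists, is
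$\alpha$-H\"older in $y$, and is $(1-2H)$-H\"older in $x$, with uniform constants.
\end{proof}

\section{Final remarks}\label{S-7}

We close with one extension and two limitations.

\begin{itemize}
\item[(i)] The constant $K_0$ in the definition of $\cP$ may be taken arbitrarily large. Hence
Theorems~\ref{thm-main} and~\ref{thm-comp} hold, with the same proofs, for $W+\psi$, where $\psi$ is
any $C^2$ function on $[0,1]$.

\smallskip
\item[(ii)] We do not decide the critical case $b\lambda^2=1$. The proof needs $\beta_W>0$, both to
make the largest fibres branch and to provide the margin in \eqref{e-margin}.

\smallskip
\item[(iii)] The renormalization requires $b$ to be an integer. The particular form of $\e$ is used
in Lemma~\ref{lem-small} and in the identity $\partial_x\Theta_\rho=2\pi i\Theta_{\rho/b}$. We make no
claim about non-integer bases or about other periodic functions.
\end{itemize}

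\appendix
\section{Fourier decay of the measures $\nu_\psi$}\label{S-A}

\begin{proof}[Proof of Lemma~\ref{lem-Fourier}]
We may assume that $|\zeta|$ is large. Write $\zeta=|\zeta|\omega$. Let $m$ be the largest integer
such that $T:=\lambda^m|\zeta|\ge\gamma^{-3m}$; it is comparable to $\log|\zeta|$. By
Lemma~\ref{lem-ren}(i),
\[
\widehat\nu_\psi(\zeta)=\int_0^1\e(-T\langle\omega,W(x)\rangle)\,
b^{-m}\sum_{A\in\Sigma_m}\e(-T\langle\omega,\psi_A(x)\rangle)\,dx .
\]
The Cauchy--Schwarz inequality gives
\[
|\widehat\nu_\psi(\zeta)|^2\le b^{-2m}\sum_{A,A'\in\Sigma_m}\int_0^1\e(TG_{A,A'}(x))\,dx,
\qquad G_{A,A'}=\langle\omega,\psi_{A'}-\psi_A\rangle .
\]
Note that $|G_{A,A'}''|\le2K_0$. Divide $[0,1]$ into intervals with lengths between $\gamma^m/2$ and
$\gamma^m$. Let $J$ be one of them, and let $z\in J$.

If $|G_{A,A'}'(z)|\ge(2K_0+1)\gamma^m$, then $|G_{A,A'}'|\ge\gamma^m$ on $J$. Integration by parts
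gives
\[
\Big|\int_J\e(TG_{A,A'}(x))\,dx\Big|\le\frac{K|J|}{T\gamma^{2m}}\le K|J|\gamma^m .
\]
For each $A$, the number of the remaining words $A'$ is at most
$KN_1(\gamma,m)\le(b\gamma)^me^{o(m)}$, by Lemma~\ref{lem-ren}(ii) and Proposition~\ref{pro-sol}. For
these words we bound the integral by $|J|$. Summing over $J$, $A$ and $A'$ gives
$|\widehat\nu_\psi(\zeta)|^2\le\gamma^me^{o(m)}$, which proves the lemma.
\end{proof}

\end{document}
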